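\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\Db}{\mathrm D^b}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\tSigma}{\widetilde\Sigma}
\newcommand{\tI}{\widetilde I}
\newcommand{\Sbar}{\overline S}

\begin{document}

\title{Derived categories need not decrease along the minimal model program}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct minimal model programs that start from a smooth projective variety $X$ and reach a smooth projective variety $X'$ whose total Betti number is larger by an arbitrarily large factor. In particular, $\Db(X')$ does not embed in $\Db(X)$.

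This disproves the embedding conjecture of Bondal--Orlov and Kawamata, already for compositions of flips and divisorial contractions. It also rules out a categorical minimal model program: no extension of the derived category to terminal varieties admits fully faithful embeddings along all MMP steps.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The minimal model program (MMP) modifies a projective variety by flips and divisorial contractions, each of which makes the canonical divisor smaller. It is expected that the variety becomes simpler in the process, and the main open form of this expectation is \emph{termination}. Termination is known for klt pairs with big boundary~\cite{Has26} and for programs with ample scaling~\cite{HH26}. In general, work of Shokurov~\cite{Sho04} and Landi~\cite{Lan26b} reduces it to the ascending chain condition for minimal log discrepancies.

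A much stronger form of the expectation is due to Bondal and Orlov~\cite{BO02} and to Kawamata~\cite{Kaw18}: the MMP should shrink the derived category. For birational smooth projective varieties, write $K_X\geq K_{X'}$ if this inequality holds after pullback to a common resolution. Their \emph{embedding conjecture} says that $\Db(X')$ then admits a fully faithful functor to $\Db(X)$. Since the MMP passes through singular varieties, the full proposal asks for a suitable category on every model, with an embedding at every step. Such a theory would make the total Betti number of $X$ an upper bound for the size of all later models, and would give a natural reason for termination.

We show that there is no such bound, even when the first and last models are both smooth.

\begin{theorem}\label{thm: total}
For every $c>0$ there are smooth complex projective varieties $X$ and $X'$ and a finite sequence of steps of the $K_X$-MMP
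\[
X=X_0\dashrightarrow X_1\dashrightarrow\cdots\dashrightarrow X_r=X'
\]
such that $\dim H^*(X',\QQ)>c\cdot\dim H^*(X,\QQ)$.
\end{theorem}

For odd cohomology, the same happens among rational varieties.

\begin{theorem}\label{thm: rational}
For every $c>0$ there is a finite sequence of steps of the $K_X$-MMP $X\dashrightarrow X'$ between smooth projective rational varieties such that
\[
\dim H^{\odd}(X',\QQ)>c\cdot\dim H^{\odd}(X,\QQ)>0.
\]
\end{theorem}

\subsection{Applications}

\subsubsection{The embedding conjecture}
A sequence of MMP steps satisfies $K_X\geq K_{X'}$, so the following disproves the embedding conjecture.

\begin{corollary}\label{cor: embedding}
For the varieties of Theorem~\ref{thm: total} or Theorem~\ref{thm: rational} with $c\geq1$, there is no fully faithful functor $\Db(X')\rightarrow\Db(X)$.
\end{corollary}

\subsubsection{The categorical MMP}
Our birational maps are actual runs of the MMP. The obstruction therefore does not depend on which categories one attaches to singular varieties.

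\begin{corollary}\label{cor: categorical}
It is impossible to assign a triangulated category $\mathcal D(V)$ to every $\QQ$-factorial terminal projective variety $V$ in such a way that
\begin{enumerate}
\item $\mathcal D(V)\simeq\Db(V)$ when $V$ is smooth, and
\item for every MMP step $V\dashrightarrow V'$ there is a fully faithful functor $\mathcal D(V')\rightarrow\mathcal D(V)$.
\end{enumerate}
Likewise, no real-valued invariant of these varieties agrees with the total Betti number in the smooth case and is non-increasing along all MMP steps.
\end{corollary}

\subsubsection{Complete runs}
Running the program to its end does not restore monotonicity.

\begin{corollary}\label{cor: mfs}
In Theorems~\ref{thm: total} and~\ref{thm: rational}, one can require that $X'$ is the total space of a Mori fiber space.
\end{corollary}

\subsection{Earlier work and scope}

The predicted embeddings exist for smooth blowups and standard flips~\cite{BO95}, for the toric MMP~\cite{Kaw06}, and for many variations of GIT quotients~\cite{HL15,BFK19}. We do not know of an earlier MMP between smooth varieties for which they fail.

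Our varieties are total spaces of semistable degenerations, and the quantity that grows is the Euler characteristic of the \emph{conductor} of a special fiber. Landi~\cite{Lan26a} constructs stable models and MMP steps for semi-dlt pairs when the exceptional locus contains no stratum of the conductor. We exploit the opposite situation, in which these strata are destroyed and created. The results of that paper are not used in the proofs.

Two ingredients are classical. The fans of \S\ref{sec: fans} are modeled on Sch\"onhardt's polyhedron~\cite{Sch28}, which cannot be triangulated without new vertices. The multiplicities of \S\ref{subsec: multiplicities} are a form of the simplicial wedge construction~\cite{BBCG15}.

We do not settle termination: our sequences are finite. They pass through singular varieties and include divisorial contractions, so they do not address a single flip between two smooth varieties, or the conjecture that $K$-equivalent varieties are derived equivalent. The dimension of the examples is large and depends on $c$.

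\subsection{Strategy of the proof}

We first write down two smooth fans $\Sigma$ and $\Sigma'$ in $\ZZ^4$. Both describe semistable degenerations. The second has the smaller canonical divisor, yet its conductor has many more torus-fixed points. This alone gives no MMP.

To obtain one, we take a common refinement of the fans, introduce a projective space for each new ray, and twist the degenerations over the product of these spaces. We arrange for the degenerate fibers to lie over a Fano hypersurface $Y$ in this product. The canonical class can then be tuned by choosing the dimensions of the projective spaces. For the right choice, a first relative MMP makes the rational map from $X$ to a certain contraction $Z'$ of $X'$ into a morphism. A second MMP, over $Z'$, ends at $X'$.

The base of the degenerations contains $Y$ as a divisor, but its cohomology misses a certain piece of $H^*(Y)$. That piece occurs in the total space once for each fixed point on the conductor, which gives Theorem~\ref{thm: rational}. The piece is an eigenspace for a finite group. A further twist makes it dominate the whole cohomology, which gives Theorem~\ref{thm: total}.

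\subsection{Structure of the paper}

In \S\ref{sec: preliminaries} we state the results we quote and set up the toric notation. In \S\ref{sec: criterion} we give a criterion for a birational map to be a run of the MMP. The fans are constructed in \S\ref{sec: fans}. The two theorems are proved in \S\ref{sec: proofs}, and the corollaries in \S\ref{sec: consequences}.

\subsection{Notation and Conventions}

We work over $\CC$, and cohomology has rational coefficients. An \emph{MMP step} is the divisorial contraction or the flip of a $K$-negative extremal ray, with no boundary. A step over a projective base is also a step over a point. Categories and functors are $\CC$-linear, functors are exact, and $\Db$ is the bounded derived category of coherent sheaves.

Fans are complete. The \emph{generators} of a fan are the primitive vectors on its rays. A function is \emph{$\Sigma$-linear} if it is linear on each cone of $\Sigma$. For a smooth fan $\Sigma$, we denote by $A_\Sigma$ the $\Sigma$-linear function equal to $1$ on all generators.

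\section{Preliminaries}\label{sec: preliminaries}

We use the following standard results.
\begin{enumerate}
\item[(R1)] If $V$ is $\QQ$-factorial and terminal and $V\rightarrow Z$ is a birational morphism of normal projective varieties, some finite sequence of MMP steps over $Z$ makes $K$ nef over $Z$~\cite[Corollary 1.4.2]{BCHM10}.
\item[(R2)] If $\alpha$ is a projective birational morphism of normal varieties and $E$ is an $\alpha$-exceptional $\QQ$-Cartier divisor with $-E$ $\alpha$-nef, then $E\geq0$~\cite[Lemma 3.39]{KM98}.
\item[(R3)] Every projective fan has a smooth projective refinement that contains all of its smooth cones~\cite[Theorem 11.1.9]{CLS11}.
\item[(R4)] A general hypersurface in a torus, with a given Newton polytope of full dimension, has Euler characteristic equal up to sign to the normalized volume of the polytope~\cite{Kou76}.
\end{enumerate}

\subsection{Toric varieties with multiplicities}\label{subsec: multiplicities}

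Let $N$ be a lattice with dual $M$. Fix a finite set $I$, nonzero vectors $v_i\in N$, and integers $n_i\geq1$ for $i\in I$. The torus
\[
\mathbb T=\Big\{t\in(\CC^*)^I:\ \prod_i t_i^{\langle m,v_i\rangle}=1\text{ for all }m\in M\Big\}
\]
acts on tuples $z=(z_i)$, $z_i\in\CC^{n_i}$, by scaling.

A \emph{labelled fan} is a smooth projective fan $\Sigma$ with a subset $I_\Sigma\subset I$ that is mapped bijectively onto the generators by $i\mapsto v_i$. We identify a cone with its set of labels, and put
\[
P_\Sigma=\big\{z:\ \{i:z_i=0\}\text{ is a cone of }\Sigma\big\}/\mathbb T.
\]
A vector $\lambda\in\ZZ^I$ is a character of $\mathbb T$, and so gives a divisor class, also written $\lambda$. We denote by $|\lambda|$ the linear system spanned by the monomials of multidegree $(\lambda_i+\langle m,v_i\rangle)_i$, for $m\in M$. Let $\lambda^\Sigma$ be the $\Sigma$-linear function with value $\lambda_i$ at $v_i$ for $i\in I_\Sigma$. The \emph{margin} of $\lambda$ at $i\notin I_\Sigma$ is $\lambda_i-\lambda^\Sigma(v_i)$.

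\begin{lemma}\label{lem: toric}
The quotient $P_\Sigma$ is a smooth projective toric variety with canonical class $(-n_i)_i$. Moreover:
\begin{enumerate}
\item If $\lambda^\Sigma$ is convex and all margins are non-negative, then $|\lambda|$ is base-point free.
\item If $\lambda^\Sigma$ is strictly convex and all margins are positive, then $\lambda$ is ample.
\item If $i\notin I_\Sigma$ and $n_i=1$, the class of $\lambda$ on $P_\Sigma$ does not depend on $\lambda_i$.
\item If all $\lambda_i>0$, then $\lambda$ has positive degree on every curve meeting the open torus.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda$ be as in (2). A point $z$ is $\lambda$-semistable if and only if there is $m\in M_\QQ$ with $\lambda_i+\langle m,v_i\rangle\geq0$ for all $i$, with equality whenever $z_i=0$. The inequalities for $i\in I_\Sigma$ define a polytope with normal fan $\Sigma$, on which the other inequalities are strict. So the semistable locus is the set used to define $P_\Sigma$. The action on it is free because the cones are smooth, and all invariant polynomials are constant because $\Sigma$ is complete. Hence $P_\Sigma$ is a smooth projective GIT quotient, and (2) holds. The canonical class is minus the sum of the coordinate divisors.

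For (1), let $\sigma$ be a maximal cone and choose $m$ with $\lambda^\Sigma=-\langle m,\cdot\rangle$ on $\sigma$. Then $\lambda_i+\langle m,v_i\rangle$ is non-negative for all $i$ and zero for $i\in\sigma$. The monomials of this multidegree have no common zero where $\{i:z_i=0\}\subset\sigma$. In (3), the coordinate $z_i$ is a nowhere vanishing section. In (4), a multiple of $\lambda$ is represented by an effective divisor whose complement is the open torus, which is affine.
\end{proof}

The open torus of $P_\Sigma$, and the rational map given by $|\lambda|$ on it, do not depend on $\Sigma$.

\subsection{Towers of blowups}\label{subsec: towers}

Let $\Theta$ be a smooth projective fan in a lattice $N_0$, and let $\rho_1,\dots,\rho_m$ be a sequence of its generators, with repetitions allowed. Write $c_k(\rho)$ for the number of occurrences of $\rho$ among $\rho_1,\dots,\rho_{k-1}$. The \emph{height function} of the sequence is the $\Theta$-linear function $\eta$ with $\eta(\rho)=c_{m+1}(\rho)$ on generators.

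Start with the product of $\Theta$ and the fan of $\PP^1$ in $N_0\oplus\ZZ$, and let $d=(0,1)$. At step $k$, make the star subdivision of the cone spanned by $d$ and $(\rho_k,c_k(\rho_k))$. The result is a smooth projective fan $\Theta[\rho_1,\dots,\rho_m]$. Its part over a cone $\sigma$ of $\Theta$ depends only on the subsequence of those $\rho_k$ that lie in $\sigma$.

\begin{lemma}\label{lem: tower}
The maximal cones of $\Theta[\rho_1,\dots,\rho_m]$ over a maximal cone $\sigma$ of $\Theta$ are:
\begin{enumerate}
\item the cone spanned by $-d$ and the vectors $(\rho,0)$, $\rho\in\sigma$;
\item the cone spanned by $d$ and the vectors $(\rho,\eta(\rho))$, $\rho\in\sigma$;
\item for each $k$ with $\rho_k\in\sigma$, the cone spanned by $(\rho_k,c_k(\rho_k)+1)$ and the vectors $(\rho,c_k(\rho))$, $\rho\in\sigma$.
\end{enumerate}
Here $\rho$ runs over the generators of $\sigma$. Moreover,
\begin{equation}\label{eq: A}
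A_{\Theta[\rho_1,\dots,\rho_m]}(v,y)=A_\Theta(v)+\operatorname{dist}\big(y,[0,\eta(v)]\big).
\end{equation}
\end{lemma}

\begin{proof}
If $\rho_k\in\sigma$, step $k$ splits the current cone of type (2) into the next cone of type (2) and one cone of type (3). The list follows by induction. The right side of~\eqref{eq: A} is linear on each listed cone and equals $1$ on its generators.
\end{proof}

\section{A criterion for being a run of the MMP}\label{sec: criterion}

\begin{definition}\label{def: datum}
Let $\phi\colon X\dashrightarrow X'$ be a birational map of smooth projective $n$-folds. A \emph{two-step datum} for $\phi$ is a pair of generically finite surjections $f\colon X\rightarrow Z$ and $f'\colon X'\rightarrow Z'$ onto projective varieties such that, with $g=f'\circ\phi$, the following hold.
\begin{enumerate}
\item[(T1)] There are an ample divisor $L$ on $Z'$ and a rational $\epsilon>0$ with $K_X\equiv_Z\epsilon\, g^*L$. Here $g^*L$ is the class on $X$ extending the pullback on the domain of $g$.
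\item[(T2)] There are a projective birational model $\widetilde X$ of $X$ on which $f$ and $g$ are both morphisms, and a closed subset $D\subset\widetilde X$, such that $\widetilde X\smallsetminus D$ is an open subset of $X$ and the image of $D$ in $Z\times Z'$ has dimension at most $n-2$.
\item[(T3)] $K_{X'}$ is $f'$-ample.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop: criterion}
If $\phi$ has a two-step datum, then $\phi$ is a finite sequence of steps of the $K_X$-MMP.
\end{proposition}

\begin{proof}
The center on $\widetilde X$ of a divisor exceptional over $X$ either lies in $D$ or is birational to its center on $X$. By (T2),
\begin{equation}\label{eq: exceptional}
\text{every divisor exceptional over $X$ has image of dimension $\leq n-2$ in $Z\times Z'$.}
\end{equation}
Passing to Stein factorizations preserves (T1), (T3) and~\eqref{eq: exceptional}. So we may assume that $Z$ and $Z'$ are normal, that $f$ and $f'$ are birational, and that $L$ is very ample. Put $H=g^*L$.

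By (R1), run an MMP $X\dashrightarrow V$ over $Z$ with $K_V$ nef over $Z$. By (T1), every step is negative for the transform of $H$. Since $H$ moves without fixed components, no step is divisorial. Thus $X\dashrightarrow V$ is an isomorphism in codimension one, and the transform $H_V$ is nef over $Z$.

We claim that $V\dashrightarrow Z'$ is a morphism. Let $\Gamma$ be the normalization of the closure of the image of $X$ in $Z\times Z'$. Take a common resolution $\alpha\colon\widehat V\rightarrow V$, $\gamma\colon\widehat V\rightarrow\Gamma$, and let $\widehat L$ be the pullback of $L$ to $\widehat V$. The divisor
\[
E=\alpha^*H_V-\widehat L
\]
is $\alpha$-exceptional and $-E$ is $\alpha$-nef, so $E\geq0$ by (R2). By~\eqref{eq: exceptional}, $E$ is also $\gamma$-exceptional. It is $\gamma$-nef, because $H_V$ is nef over $Z$ and $\widehat L$ comes from $\Gamma$. So $E\leq0$ by (R2). Hence $\widehat L=\alpha^*H_V$, the fibers of $\alpha$ are contracted in $Z'$, and the claim follows.

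Now run an MMP $V\dashrightarrow V'$ over $Z'$ with $K_{V'}$ nef over $Z'$. Both $V'$ and $X'$ are terminal with nef canonical class over $Z'$. They are therefore isomorphic in codimension one, and their canonical classes agree on a common resolution~\cite[\S3.8]{KM98}. By (T3), $V'\dashrightarrow X'$ is a morphism. It is small and $X'$ is smooth, so it is an isomorphism.
\end{proof}

\begin{lemma}\label{lem: twist}
Suppose a finite group $G$ acts compatibly on $X$, $X'$, $Z$, $Z'$ and $(\widetilde X,D)$ in a two-step datum. If $G$ acts freely on a smooth projective variety $W$, then
\[
(X\times W)/G\dashrightarrow(X'\times W)/G
\]
has a two-step datum.
\end{lemma}

\begin{proof}
Apply $(-\times W)/G$ to every variety in the datum. Replace $L$ by the sum of its translates, add a $G$-linearized ample class from $W$, and descend. The class from $W$ is trivial over $Z\times W$. Conditions (T1)--(T3) hold on the products, and they descend along the finite \'etale quotient maps.
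\end{proof}

\section{Two fans}\label{sec: fans}

Let $N=\ZZ^4$ with coordinates $(e,h,x,y)$, and let $\Omega=\{e\leq0\}\cup\{h\leq0\}$. A generator is \emph{vertical} if $h>0$ on it. A maximal cone is \emph{double} if it has at least two vertical generators.

\begin{proposition}\label{prop: fans}
For every $c>0$ there are smooth projective fans $\Sigma$ and $\Sigma'$ in $N$ with the following properties.
\begin{enumerate}
\item[(F1)] Neither $e$ nor $h$ changes sign on any cone, and both take values in $\{-1,0,1\}$ on generators. The only generator with $h<0$ is $(0,-1,0,0)$. Every generator of $\Sigma'$ is a generator of $\Sigma$.
\item[(F2)] $\Sigma$ refines $\Sigma'$ on $\Omega$.
\item[(F3)] $A_\Sigma\leq A_{\Sigma'}$.
\item[(F4)] Let $\nu$ be the number of double cones of $\Sigma$. Let $\nu'$ be the number of double cones of $\Sigma'$, where a cone with $k$ generators in $\{e=1\}$ counts $2^{-k}$. Then $\nu'>c\nu>0$.
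\end{enumerate}
\end{proposition}

\begin{proof}
Fix $q\geq2$ and put $p=q^2$.

\emph{Two fans in dimension three.}
Let $\Theta_0$ be the fan of $\PP^1\times\PP^1$ in the $(e,h)$-plane, and let $\mathbf e=(1,0)$ and $\mathbf h=(0,1)$. With exponents denoting repetition, set
\[
\Theta=\Theta_0[\mathbf h^{q-1},\mathbf e,\mathbf h,\mathbf e^{p-1}],\qquad
\Theta'=\Theta_0[\mathbf e^{p},\mathbf h^{q}].
\]
These fans have the same generators, namely
\[
u_i=(1,0,i)\ \ (0\leq i\leq p),\qquad w_j=(0,1,j)\ \ (0\leq j\leq q),
\]
together with $u_-=(-1,0,0)$, $(0,-1,0)$ and $\pm d=(0,0,\pm1)$. By~\eqref{eq: A}, $A_\Theta=A_{\Theta'}$. The two fans differ only in the interior of the cone
\[
\Pi=\{e\geq0,\ h\geq0,\ 0\leq x\leq pe+qh\}.
\]
By Lemma~\ref{lem: tower}, the maximal cones of $\Theta$ in $\Pi$ are
\begin{align}
&\langle u_0,w_j,w_{j+1}\rangle\ \ (0\leq j\leq q-2), &&\langle u_0,u_1,w_{q-1}\rangle,\label{eq: left}\\
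&\langle u_i,u_{i+1},w_q\rangle\ \ (1\leq i\leq p-1), &&\langle u_1,w_{q-1},w_q\rangle.\label{eq: right}
\end{align}
Those of $\Theta'$ are $\langle u_i,u_{i+1},w_0\rangle$ for $0\leq i<p$ and $\langle u_p,w_j,w_{j+1}\rangle$ for $0\leq j<q$.

\emph{Two height functions.}
Define a $\Theta$-linear function $\eta$ and a $\Theta'$-linear function $\eta'$ by
\[
\eta(u_i)=p-i\ \ (i\geq1),\qquad \eta(w_j)=q\ \ (j<q),\qquad \eta'(w_j)=q-j,
\]
with value $0$ on all remaining generators. We claim that $\eta\geq\eta'$. This holds on generators, hence outside $\Pi$. On $\Pi$ we have
\[
\eta'=\min(qh,\ qh+pe-x).
\]
Evaluating on generators shows that $\eta\geq qh$ on the cones~\eqref{eq: left}, and that $\eta\geq qh+pe-x$ on the cones~\eqref{eq: right}. The claim follows.

\emph{The fans in dimension four.}
Choose a sequence of generators in which each $\rho$ occurs $\eta'(\rho)$ times, and let $\Sigma'$ be the resulting tower over $\Theta'$. Extend it to a sequence in which each $\rho$ occurs $\eta(\rho)$ times, and let $\Sigma$ be the resulting tower over $\Theta$. Property (F1) is clear. On $\Omega$ the fans $\Theta$ and $\Theta'$ agree, so there $\Sigma$ is obtained from $\Sigma'$ by further subdivisions. This is (F2). Property (F3) follows from~\eqref{eq: A} and $\eta\geq\eta'$.

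It remains to count. Let $\sigma$ be a maximal cone of $\Theta$. By Lemma~\ref{lem: tower}, the number of double cones of $\Sigma$ over $\sigma$ is $2+\sum_{\rho\in\sigma}\eta(\rho)$ if $\sigma$ contains two of the $w_j$. It is $\eta(w_j)$ if $\sigma$ contains exactly one $w_j$, and zero otherwise. The nonzero contributions are as follows.
\[
\begin{array}{l|c|c}
\sigma&\text{number of such }\sigma&\text{double cones over each}\\ \hline
\langle u_0,w_j,w_{j+1}\rangle,\ \langle u_-,w_j,w_{j+1}\rangle,\ j\leq q-2&2(q-1)&2q+2\\
\langle u_1,w_{q-1},w_q\rangle&1&p+q+1\\
\langle u_-,w_{q-1},w_q\rangle&1&q+2\\
\langle u_0,u_1,w_{q-1}\rangle,\ \langle u_0,w_0,-d\rangle,\ \langle u_-,w_0,-d\rangle&3&q
\end{array}
\]
Thus $\nu=p+4q^2+5q-1=5q^2+5q-1$.

In $\Sigma'$ there are $q$ double cones over each of the $p$ cones $\langle u_i,u_{i+1},w_0\rangle$, and each counts $1/4$. So $\nu'\geq q^3/4$, and (F4) holds for $q\gg0$.
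\end{proof}

\section{Proofs of the main results}\label{sec: proofs}

Fix $c>0$ and fans $\Sigma$, $\Sigma'$ as in Proposition~\ref{prop: fans}.

\subsection{The multiplicities}

Set
\[
A=A_\Sigma,\qquad A'=A_{\Sigma'}+\max(e,0).
\]
Choose strictly convex support functions $\psi$ for $\Sigma$ and $\psi'$ for $\Sigma'$ that take positive even values on $N\smallsetminus\{0\}$. Let $\psi''$ be the $\Sigma$-linear function that agrees with $\psi'$ on the generators of $\Sigma$, and put $\delta=\psi''-\psi'$. By convexity $\delta\geq0$, and $\delta$ is even on $N$.

By (F2) and (R3), there is a smooth projective common refinement $\tSigma$ of $\Sigma$ and $\Sigma'$ that agrees with $\Sigma$ on $\Omega$. Let $\xi_j$, $j\in J$, be its generators that are not generators of $\Sigma$. They satisfy $e(\xi_j)>0$ and $h(\xi_j)>0$. After further star subdivisions of maximal cones in $\{e\geq0,\ h\geq0\}$, we may assume that $|J|$ is positive and even.

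Choose an even integer $\ell>\max_j\delta(\xi_j)$, and put
\begin{equation}\label{eq: aj}
v_j=\ell\xi_j,\qquad a_j=A(v_j)+\tfrac1\ell\,\delta(v_j).
\end{equation}
Each $a_j$ is a positive even integer. By (F3), $A'(\xi_j)\geq A(\xi_j)+1$, and therefore
\begin{equation}\label{eq: slack}
a_j<A'(v_j).
\end{equation}

We apply \S\ref{subsec: multiplicities} to the index set $I=\tI\sqcup U\sqcup J$, where
\begin{itemize}
\item $\tI$ labels the generators of $\tSigma$, with $n_i=1$;
\item $U$ labels a second copy of the generators of $\Sigma'$ with $e=1$, with $n_i=2$;
\item $J$ labels the vectors $v_j$, with $n_j=a_j+2\geq4$.
\end{itemize}
The fans $\tSigma$ and $\Sigma$ take their labels from $\tI$. The fan $\Sigma'$ takes its labels from $U$ when $e=1$ and from $\tI$ otherwise. Define three vectors in $\ZZ^I$:
\[
\omega_i=\begin{cases}\psi(v_i)+1&i\in U,\\ \psi(v_i)&i\notin U,\end{cases}
\qquad
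\omega'_i=\psi'(v_i),
\qquad
\kappa_i=\begin{cases}-a_i&i\in J,\\ -n_i&i\notin J.\end{cases}
\]
Then $\kappa^\Sigma=-A$ and $\kappa^{\Sigma'}=-A'$. By Lemma~\ref{lem: toric}(1), $|\omega|$ is base-point free on $P_\Sigma$ and $P_{\tSigma}$, and $|\omega'|$ is base-point free on $P_{\Sigma'}$ and $P_{\tSigma}$.

Let $G$ be the group of all sign changes of the coordinates $z_{j,1},\dots,z_{j,n_j}$, for $j\in J$. Let $\chi\colon G\rightarrow\{\pm1\}$ be the product of the signs.

\subsection{The base}

Let $P=\prod_{j\in J}\PP^{n_j-1}$, with hyperplane classes $M_j$. Its dimension is even. Let $F$ be a general linear combination of the squares of the multilinear monomials, and set
\[
Y=\{F=0\}\subset P,\qquad C_j=Y\cap\{z_{j,1}=0\}.
\]
These are $G$-invariant, and smooth by Bertini's theorem. Since $-K_Y=\sum a_jM_j$, the variety $Y$ is Fano.

Blow up $C_j$ exactly $h(v_j)+2$ times for each $j$, in any order. At each stage $C_j$ is regarded as a divisor in the strict transform of $Y$, which is isomorphic to $Y$. We obtain a smooth rational $G$-variety $S$ containing $Y$ as a divisor, with
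\begin{equation}\label{eq: normal}
Y|_Y=-\sum_j h(v_j)M_j.
\end{equation}

\begin{lemma}\label{lem: contraction}
There is a $G$-equivariant morphism $S\rightarrow\Sbar$ onto a projective variety that contracts $Y$ to a point and embeds $S\smallsetminus Y$.
\end{lemma}

\begin{proof}
This is Castelnuovo's argument. Every class on $S$ restricts on $Y$ to a combination of the $M_j$, and all $h(v_j)$ in~\eqref{eq: normal} are positive. Adding a nef class from $P$ to an ample class and taking a multiple, we find a very ample $B$ and $k>0$ with $H^1(S,B)=0$ and $(B+kY)|_Y\sim0$. For $1\leq i\leq k$, the class $(B+iY)|_Y$ is nef on the Fano variety $Y$, so its $H^1$ vanishes. By induction $H^1(S,B+(k-1)Y)=0$, and so $B+kY$ has a section with no zero on $Y$. The system $|B+kY|$ gives the morphism. It is equivariant since $G$ acts trivially on $\operatorname{Pic}S$.
\end{proof}

Let $R\rightarrow P$ be the $\PP^1$-bundle with coordinates $(r_+,r_-,(z_j)_{j\in J})$, taken modulo the torus $\{t_+t_-^{-1}\prod_jt_j^{h(v_j)}=1\}$. Let $R_0=\{r_+=0\}$ and $R_\infty=\{r_-=0\}$ be its two sections, and $R^\circ$ their complement. The formula
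\[
r_+/r_-=F/F_1,\qquad F_1=\prod_jz_{j,1}^{h(v_j)+2},
\]
defines a rational section of $R$. It is $G$-equivariant because $\ell$ is even.

At each blowup, subtract the new exceptional divisor from the pullbacks of both $\operatorname{div}F$ and $\operatorname{div}F_1$. Both stay effective, and the restriction of the second to $Y$ drops by $C_j$. At the end, the first is $Y$ and the second is disjoint from $Y$. The rational section therefore extends to a morphism
\[
s\colon S\rightarrow R\qquad\text{with}\qquad s^*R_0=Y.
\]

\subsection{The varieties}

Let $\Lambda$ be one of $\Sigma$, $\Sigma'$, $\tSigma$. The monomials
\[
r_\pm=\prod_{i\in\tI}z_i^{\max(\pm h(v_i),0)}
\]
do not vanish simultaneously on $P_\Lambda$, and they define a morphism $\pi\colon P_\Lambda\rightarrow R$. By (F1), $r_-$ is a single coordinate. Define
\[
X=P_\Sigma\times_RS,\qquad X'=P_{\Sigma'}\times_RS.
\]

For a cone $\tau$ of $\Lambda$, let $P_\tau\subset P_\Lambda$ be the stratum where $\{i:z_i=0\}=\tau$, and put $Q_\tau=\prod_{i\notin\tau\cup J}\PP^{n_i-1}$. Then $P_\tau\rightarrow Q_\tau\times P$ is a torsor under the torus with cocharacter lattice $N/\langle\tau\rangle$. On this lattice $h$ is a primitive character when $\tau\subset\{h=0\}$. Consequently, $P_\tau$ is a torsor under a torus as follows:
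\begin{equation}\label{eq: strata}
\begin{array}{l|c|c}
\tau&\text{base of the torsor}&\text{rank of the torus}\\ \hline
h>0\text{ on some generator}&Q_\tau\times R_0&4-\dim\tau\\
h=0\text{ on }\tau&Q_\tau\times R^\circ&3-\dim\tau\\
h<0\text{ on some generator}&Q_\tau\times R_\infty&4-\dim\tau
\end{array}
\end{equation}

\begin{lemma}\label{lem: smooth}
The varieties $X$ and $X'$ are smooth, projective and rational, of dimension $n=\dim P_\Sigma-1$. On both, the canonical class is numerically equivalent to $\kappa$ over $\Sbar$.
\end{lemma}

\begin{proof}
The argument is the same for both. By~\eqref{eq: strata}, and since $r_-$ is a coordinate, $\pi$ is smooth over $R\smallsetminus R_0$. At points over $R_0$, the image of $d\pi$ contains the tangent space of $R_0$, and $s$ is transversal to $R_0$. So $\pi$ and $s$ are transversal, and $X$ is smooth of pure dimension $n$. By~\eqref{eq: strata}, the part of $X$ over $P_\tau$ has codimension $\dim\tau$. The dense part $\tau=0$ is a torus torsor over an irreducible rational variety, so $X$ is irreducible and rational.

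By transversality, $K_X$ is the sum of the pullbacks of $K_{P_\Sigma}$ and $K_S-s^*K_R$. Since $s^*R_0=Y$ and $R_0\simeq P$, adjunction gives
\[
(K_S-s^*K_R)|_Y=K_Y-K_P|_Y=2\sum_jM_j.
\]
A curve of $X$ contracted in $\Sbar$ maps to a point of $S$ or into $Y$. On such a curve, $K_X$ has the same degree as $K_{P_\Sigma}+2\sum M_j=\kappa$.
\end{proof}

Let $\phi\colon X\dashrightarrow X'$ be the identity over the open torus. Let $f\colon X\rightarrow Z$ be given by $|\omega|$ together with the map to $\Sbar$, where $Z$ is the image. Define $f'\colon X'\rightarrow Z'$ in the same way using $|\omega'|$.

\begin{proposition}\label{prop: datum}
The morphisms $f$ and $f'$ form a $G$-equivariant two-step datum for $\phi$.
\end{proposition}

\begin{proof}
Equivariance is clear, as both linear systems are spanned by monomials. The open torus lies over $S\smallsetminus Y$, so Lemmas~\ref{lem: toric}(4) and~\ref{lem: contraction} show that no curve meeting its preimage is contracted. Hence $f$ and $f'$ are generically finite.

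\emph{Proof of (T2).}
Let $\tilde\jmath\in\tI$ be the label of $\xi_j$, and let $D_j=\{z_{\tilde\jmath}=0\}\subset P_{\tSigma}$. A cone of $\tSigma$ containing no $\xi_j$ is a cone of $\Sigma$. So $P^\circ=P_{\tSigma}\smallsetminus\bigcup_jD_j$ is also an open subset of $P_\Sigma$. Let $\widetilde X$ be the closure of $P^\circ\times_RS$ in $P_{\tSigma}\times_RS$, and let $D$ be the preimage of $\bigcup_jD_j$. Both $f$ and $g=f'\circ\phi$ are morphisms on $\widetilde X$.

Since $h(\xi_j)>0$, the set $D$ lies over $Y$ and maps to a point of $\Sbar$. In every monomial of $|\omega|$ or $|\omega'|$, the degree in $z_j$ is $\ell$ times the degree in $z_{\tilde\jmath}$, because $v_j=\ell\xi_j$. The monomials that do not vanish on $D_j$ therefore do not involve $z_j$. So all fibers of the map on $D_j$ given by the two systems have dimension at least $n_j-1\geq3$. As $\dim D_j=n$, the image of $D$ has dimension at most $n-3$.

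\emph{Proof of (T1).}
The complement of $P^\circ$ in $P_\Sigma$ is a union of strata $P_\tau$ with $\dim\tau\geq2$, so its preimage in $X$ has codimension at least two. Let $L$ be the sum of the hyperplane class of $|\omega'|$ and an ample class from $\Sbar$. Then $g^*L\equiv_{\Sbar}\omega'$.

Consider $\mu=\ell\kappa-\omega'$ on $P_\Sigma$. We have $\mu^\Sigma=-\ell A-\psi''$. By~\eqref{eq: aj}, the margin of $\mu$ at $j\in J$ is
\[
-\ell a_j+\ell A(v_j)+\delta(v_j)=0.
\]
By Lemma~\ref{lem: toric}(3), we may change $\mu$, without changing its class, so that its margins on $\tI\smallsetminus I_\Sigma$ vanish too. Now $\omega^\Sigma=\psi$ is strictly convex, and $\omega$ has margin $1$ on $U$ and margin $0$ elsewhere. By Lemma~\ref{lem: toric}(1), both $k\omega+\mu$ and $k\omega-\mu$ are nef for $k\gg0$. So $\mu$ has degree zero on every curve contracted by $f$. By Lemma~\ref{lem: smooth}, $K_X\equiv_Z\frac1\ell\,g^*L$.

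\emph{Proof of (T3).}
On $P_{\Sigma'}$, the function $(k\omega'+\kappa)^{\Sigma'}=k\psi'-A'$ is strictly convex for $k\gg0$. The margin of $k\omega'+\kappa$ at $j\in J$ is $A'(v_j)-a_j$, which is positive by~\eqref{eq: slack}. All other indices outside $I_{\Sigma'}$ have multiplicity one. By Lemma~\ref{lem: toric}(2) and (3), $k\omega'+\kappa$ is ample on $P_{\Sigma'}$. It is therefore ample on $X'$ over $S$. Since $Y$ embeds in $R$, the preimage of $Y$ in $X'$ embeds in $P_{\Sigma'}$, so the class is ample over $\Sbar$ as well. As $\omega'$ is trivial over $Z'$, Lemma~\ref{lem: smooth} shows that $K_{X'}$ is $f'$-ample.
\end{proof}

\subsection{Cohomology}

For a $G$-variety $V$, define
\[
\beta_\chi(V)=\sum_{k,w}(-1)^{k+w}\dim\big(\operatorname{gr}^W_wH^k_c(V)\big)^\chi,\qquad
\beta_{\odd}(V)=\sum_{k,\ w\text{ odd}}(-1)^{k+w}\dim\operatorname{gr}^W_wH^k_c(V).
\]
For smooth projective $V$, these are $\dim H^*(V)^\chi$ and $\dim H^{\odd}(V)$. Both are additive over $G$-invariant stratifications. Both are multiplied by $m$ on taking the product with $\PP^{m-1}$, and both vanish on $G$-equivariant torsors under a torus of positive rank, by the Gysin sequence.

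\begin{lemma}\label{lem: base cohomology}
For $\beta\in\{\beta_\chi,\beta_{\odd}\}$, we have $\beta(S)=0$ and $\beta(Y)>0$.
\end{lemma}

\begin{proof}
By the blowup formula, $H^*(S)$ is a sum of $H^*(P)$ and copies of the $H^{*-2}(C_j)$. The sign change of $z_{j,1}$ fixes $C_j$ pointwise and has $\chi=-1$, so $\beta_\chi(C_j)=0$. Also, $C_j$ is a smooth ample divisor of even dimension in a product of projective spaces, so $\beta_{\odd}(C_j)=0$ by the Lefschetz theorem. Thus $\beta(S)=0$.

Let $Y^\circ$ be the intersection of $Y$ with the open torus of $P$. Every other toric stratum of $Y$ is fixed pointwise by a single sign change, so its cohomology has no $\chi$-part. Since all $n_j$ are even, $\chi$ factors through the image $\overline G$ of $G$ in $\operatorname{Aut}P$. This group acts freely on $Y^\circ$. Hence
\[
\sum_k(-1)^k\dim H^k(Y)^\chi=\sum_k(-1)^k\dim H^k_c(Y^\circ)^\chi
\]
is the Euler characteristic of $Y^\circ/\overline G$. Squaring the coordinates identifies this quotient with a general multilinear hypersurface in the torus, whose Euler characteristic is nonzero by (R4). So $\beta_\chi(Y)>0$. By the Lefschetz theorem, $H^*(Y)^\chi$ lies in degree $\dim Y$, which is odd. So $\beta_{\odd}(Y)>0$.
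\end{proof}

\begin{proposition}\label{prop: count}
For $\beta\in\{\beta_\chi,\beta_{\odd}\}$,
\[
\beta(X)=2^{|U|}\,\nu\,\beta(Y),\qquad\beta(X')=2^{|U|}\,\nu'\,\beta(Y).
\]
\end{proposition}

\begin{proof}
Let $\Lambda$ be $\Sigma$ or $\Sigma'$. Give a cone $\tau$ the weight
\[
\dim H^*(Q_\tau)=2^{|U\smallsetminus\tau|}.
\]
Let $c_+$ and $c_-$ be the total weights of the maximal cones in $\{h\geq0\}$ and $\{h\leq0\}$. Let $c_0$ be the total weight of the three-dimensional cones in $\{h=0\}$. Only the strata with a torus of rank zero in~\eqref{eq: strata} contribute, so
\[
\beta(P_\Lambda\times_RS)=c_+\,\beta(Y)+c_0\,\beta(s^{-1}R^\circ)+c_-\,\beta(s^{-1}R_\infty).
\]

Each three-dimensional cone in $\{h=0\}$ is a face of one maximal cone on each side. These cones have the same weight, since $h=0$ on $U$. In this way we obtain all maximal cones in $\{h\leq0\}$, and exactly those in $\{h\geq0\}$ that are not double. Hence $c_-=c_0$, and $c_+-c_0$ is the total weight of the double cones. That weight is $2^{|U|}\nu$ for $\Sigma$ and $2^{|U|}\nu'$ for $\Sigma'$. The displayed sum equals $(c_+-c_0)\beta(Y)+c_0\beta(S)$, and $\beta(S)=0$.
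\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: rational}]
By Lemma~\ref{lem: smooth} and Propositions~\ref{prop: criterion} and~\ref{prop: datum}, the map $\phi$ is a finite sequence of MMP steps between smooth projective rational varieties. By Proposition~\ref{prop: count} and Lemma~\ref{lem: base cohomology}, their odd cohomology is nonzero, and the ratio of the dimensions is $\nu'/\nu>c$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: total}}

We need a variety with a free $G$-action whose cohomology is almost entirely of type $\chi$.

\begin{lemma}\label{lem: amplifier}
There are smooth projective varieties $W_k$ with free $G$-action such that
\[
H^*(W_k)=H^*(W_k)^G\oplus H^*(W_k)^\chi
\qquad\text{and}\qquad
\theta_k:=\frac{\dim H^*(W_k)^G}{\dim H^*(W_k)^\chi}\longrightarrow0.
\]
\end{lemma}

\begin{proof}
Let $T$ be an abelian threefold, and let $B\subset T$ be the preimage of a general very ample divisor of $T/\pm1$. It is a smooth surface on which $-1$ acts freely. Let $H^\pm$ be the eigenspaces in $H^*(B)$. By the Lefschetz theorem and duality, $H^1(B)$ and $H^3(B)$ have dimension $6$ and lie in $H^-$. The action is free, so $H^+$ and $H^-$ have the same Euler characteristic. It follows that $\dim H^-=\dim H^++24$.

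Let $B_k$ be the quotient of $B^k$ by the kernel of the product map $\{\pm1\}^k\rightarrow\{\pm1\}$. It is smooth, and
\[
H^*(B_k)=(H^+)^{\otimes k}\oplus(H^-)^{\otimes k}
\]
is the eigenspace decomposition for the residual involution. Let $G$ act on $B_k$ through $\chi$ and this involution. Embed $G$ in the $2$-torsion of an abelian variety $T_0$. Translations act freely on $T_0$ and trivially on its cohomology. Then $W_k=T_0\times B_k$ has the required properties, with $\theta_k=(\dim H^+/\dim H^-)^k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: total}]
By Proposition~\ref{prop: datum}, Lemma~\ref{lem: twist} and Proposition~\ref{prop: criterion}, the map
\[
(X\times W_k)/G\dashrightarrow(X'\times W_k)/G
\]
is a finite sequence of MMP steps between smooth projective varieties. By the K\"unneth formula, the ratio of their total Betti numbers is
\[
\frac{\beta_\chi(X')+\theta_k\dim H^*(X')^G}{\beta_\chi(X)+\theta_k\dim H^*(X)^G}.
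\]
By Proposition~\ref{prop: count} and Lemma~\ref{lem: base cohomology}, this tends to $\nu'/\nu>c$ as $k\rightarrow\infty$.
\end{proof}

\section{Consequences for derived categories}\label{sec: consequences}

\begin{proof}[Proof of Corollary~\ref{cor: embedding}]
By Orlov's theorem, a fully faithful functor between derived categories of smooth projective varieties is a Fourier--Mukai transform, with kernel unique up to isomorphism~\cite{Orl97}, \cite[Theorem 5.14]{Huy06}. Suppose $\Phi\colon\Db(X')\rightarrow\Db(X)$ is fully faithful. Its right adjoint is also a Fourier--Mukai transform, and by uniqueness the composite has kernel $\cO_\Delta$. The induced maps on cohomology respect composition and parity~\cite[\S5.2]{Huy06}. So $H^*(X')$ injects into $H^*(X)$, and $H^{\odd}(X')$ injects into $H^{\odd}(X)$. This contradicts the inequality in either theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: categorical}]
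Take the sequence of Theorem~\ref{thm: total} with $c=1$. Composing the functors along it would contradict Corollary~\ref{cor: embedding}. An invariant as in the last sentence would contradict the theorem directly.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: mfs}]
The maps constructed for both theorems have two-step data. Apply Lemma~\ref{lem: twist} with the trivial group and $W=\PP^1$. Then $X\times\PP^1\dashrightarrow X'\times\PP^1$ is a finite sequence of MMP steps, and $X'\times\PP^1\rightarrow X'$ is a Mori fiber space. Rationality and the ratios of Betti numbers are unchanged.
\end{proof}

\end{document}
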